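\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{exam}[theo]{Examples}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\Gm{{\mathbb G}_m}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\cS{{\mathcal S}}
\def\hD{\widehat\Delta}
\def\Spec{\mathrm{Spec}\,}
\def\Res{\mathrm{Res}}
\def\cd{\mathrm{cd}\,}
\def\pf{\medskip\noindent\textbf{Proof} }
\def\item{\par\smallskip\noindent}

\begin{document}

\title{\Large Rigidity theorems for $\A^1$-homotopy groups\\ and other functors without transfers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
By a theorem of Suslin [Su], the torsion and cotorsion of the $K$-groups of an algebraically closed field do not change on passing to a larger algebraically closed field. Jannsen [Ja] extended this to many other functors, by means of their transfer maps. Here we prove rigidity for the unstable $\A^1$-homotopy type of a smooth projective rational variety. There are no transfers in this setting, and the fundamental group is usually not nilpotent.

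\medskip
Let $k$ be algebraically closed of characteristic zero. A \emph{motivic space} is an $\A^1$-invariant Nisnevich sheaf of spaces on smooth $k$-varieties. A smooth variety $X$ has a universal map to a motivic space $L_{mot}X$, whose homotopy sheaves are the $\pi_i^{\A^1}(X)$. For a pointed motivic space $\X$ we consider the following functors of an algebraically closed extension $K$ of $k$.

\item (1) $V(K)=\pi_i(\X(K))$, for $i\ge2$.
\item (2) $V(K)=\pi_1(\X(K))_{tors}$, the elements of finite order.
\item (3) $V(K)=H_i(\X(K),\Z)$, for $i\ge 0$.

\begin{defi}
A presheaf is birational if it inverts dense open immersions. Let $\X\to L_b\X$ be the universal map to a birational presheaf. We call $\X$ birationally trivial if it is a connected sheaf and $L_b\X$ is contractible.
\end{defi}

\begin{exam}
The following are birationally trivial (see Section 5 for $L_b$).
\item (i) $L_{mot}X$, for every smooth $\A^1$-connected variety $X$. Indeed, some dense open immersion $U\to X$ is null-homotopic in $L_{mot}X$. This includes all smooth proper retract rational varieties {\rm [AM]}.
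\item (ii) $\P^1\wedge\Y$, for every pointed motivic space $\Y$.
\item (iii) $L_{mot}BG$, for a reductive group $G$.
\end{exam}

\noindent Our main result is the following.

\begin{theo}
Let $\X$ be birationally trivial and $n\ge1$.
\item (a) For each of the functors (1)--(3) there are isomorphisms
$$V(k)[n]\xrightarrow{\ \cong\ }V(K)[n]\qquad\mbox{and}\qquad V(k)/n\xrightarrow{\ \cong\ }V(K)/n .$$
(b) Restriction is an isomorphism $H^*_{\acute et}(\X,\Z/n)\cong H^*(\X(k),\Z/n)$.
\item (c) Let $X$ be a smooth $\A^1$-connected variety over $\C$. Then $(L_{mot}X)(\C)\to X^{an}$ is an isomorphism on homology with finite coefficients, and there are $\Q$-vector spaces $V_i$ and an exact sequence
$$\cdots\to V_i\to\pi_i^{\A^1}(X)(\C)\to\pi_i(X^{an})\to V_{i-1}\to\cdots$$
which ends with $\pi_2(X^{an})\to V_1\to\pi_1^{\A^1}(X)(\C)_{tors}\to0$.
\end{theo}

\noindent The proof needs a structure theorem, which also shows that (2) is an abelian group.

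\begin{theo}
Let $\X$ be birationally trivial. Then $\pi_1(\X(F))$ is locally nilpotent for every field $F\supset k$. If $F$ is algebraically closed, this group is divisible and its torsion is central.
\end{theo}

\begin{rem}
(a) The linear prototype of Theorem 0.3 is the theorem of Suslin and Voevodsky on singular homology {\rm [SV]}. For $\P^1$-spectra, rigidity is proved in {\rm [AD]} and a comparison with topology in {\rm [Le5]}.
\item (b) Morel announced case 0.2 (iii), for simply connected $G$, in his work on the Friedlander--Milnor conjecture {\rm [Mo2]}. Mattis {\rm [Ma]} proved rigidity for the $\ell$-completed \'etale sheafification of simply connected $2$-effective motivic spaces, and Asok, Bachmann and Hopkins {\rm [ABH]} resolve such spaces by $\P^1$-spectra. So the simply connected case is close to known results. The new point is that we assume nothing about $\pi_1$ or its action. Note that no smooth proper variety of positive dimension is $\A^1$-simply connected {\rm [AM]}.
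\item (c) We do not treat positive characteristic, or the real and henselian extensions of {\rm [Ja]}. Nothing is claimed about the homology of the discrete group $G(k)$.
\end{rem}

\begin{exam}
(a) By 0.3 (c), every torsion class in $\pi_i(X^{an})$, $i\geq 2$, comes from $\pi_i^{\A^1}(X)(\C)$.
\item (b) Let $X$ be the blow-up of $\P^2_\C$ in at least two points. Its rational curves have nonzero iterated Whitehead products of every length in $X^{an}$. These are realized by commutators in the sheaf $\pi_1^{\A^1}(X)$, which is therefore not nilpotent.
\end{exam}

\noindent
Theorem 0.3 follows from a statement about all connected motivic spaces: the only obstruction to rigidity is birational (Theorem 6.1). The main step is to show that, on schemes of bounded dimension, the deep terms of the lower central series of $\pi_1$ are invisible modulo $n$. This rests on a non-abelian analogue of a theorem of Levine on contractions (Theorem 4.2).

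\section{Abelian sheaves}

In Sections 1--4, $k$ is any field of characteristic zero containing $\sqrt{-1}$, so the results also apply over extensions of $k$. Sheaves are Nisnevich sheaves, extended to essentially smooth schemes by passing to the limit. The letter $O$ denotes the henselization of a smooth variety at a point. Thus $O=\kappa\{x_1,\dots,x_m\}$, where $\kappa$ is the residue field. If $m=1$ we call $O=\kappa\{\pi\}$ a \emph{trait} and write $K$ for its fraction field. We write $\hD^j_O$ for the semilocalization of the algebraic simplex $\Delta^j_O$ at the vertices of its closed fibre.

An \emph{invariant group} is a strongly $\A^1$-invariant sheaf of groups $\Gamma$. Its contraction $\Gamma_{-s}(S)$ consists of the sections over $\Gm^s\times S$ which are trivial whenever a coordinate equals $1$. We use the following results of Morel [Mo1, Chapters 2, 5, 6, 7]. The sheaves $\pi_i$, $i\ge1$, of a motivic space are invariant groups. Abelian invariant groups are strictly $\A^1$-invariant. Contraction is an exact functor on invariant groups. For connected $S$, the group $\Gamma(S)$ is the subgroup of $\Gamma(k(S))$ of elements regular in codimension one. If $\Gamma_{-1}=1$, then $\Gamma$ is birational.

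\begin{defi}
An invariant group $\Gamma$ is $s$-generated if it has no invariant quotient $Q\ne1$ with $Q_{-s}=1$. An element of $\Gamma(F)$, $F$ a field, is $R$-trivial if it equals $\gamma(0)$, where $\gamma\in\Gamma(U)$, $U\subset\A^1_F$ is an open set containing $0$ and $1$, and $\gamma(1)=1$.
\end{defi}

The $R$-trivial elements form a normal subgroup. Let $f_j$ and $s_j$ be the effective covers and slices of motivic $S^1$-spectra. We quote four results.

\item (I) The functors $f_j$ preserve connectivity [Le4], and $\Omega_{\Gm}f_{j+1}\simeq f_j\Omega_{\Gm}$ [Le2, 7.4.2].
\item (II) If $F$ is the fraction field of $O$, then $|E(\hD^\bullet_O)|\simeq|E(\hD^\bullet_F)|\simeq s_0E(F)$. The first equivalence is the moving lemma [Le1, 2.6.2] for the closed point, and the second is [Le2, 7.1.1].
\item (III) Let $A$ be an abelian invariant group. For $j\ge3$, $f_jA$ underlies a $\P^1$-spectrum in the heart of the $j$-effective $t$-structure ([Ba, \S4], proving [BY, Conjecture 6.10]). If $j\geq1$ and $A_{-j-1}=0$, then $f_jA$ underlies a Voevodsky motive ([Le3, Theorem 1 and \S9]; the tower constructed there then has one layer).
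\item (IV) If a $\P^1$-spectrum is killed by a positive integer and $O$ has residue field $k$, its values on $O$ and on $k$ agree [AD].

\begin{prop}
Let $A$ be an abelian invariant group.
\item (a) The complex $A(\hD^\bullet_O)$ computes $s_0A(O)$.
\item (b) If $O$ has residue field $k$, the fibre of $f_1A(O)\to f_1A(k)$ has uniquely divisible homotopy groups.
\item (c) Let $A$ be $s$-generated, $s\ge1$. Then $A_{-1}$ is $(s-1)$-generated, and $\Res_{L/k}A_L$ is $s$-generated for every finite extension $L/k$. If $s\ge3$ and $s>\cd k$, then $A(k)$ is divisible.
\end{prop}

\pf (a) By (II), $|f_1A(\hD^\bullet_O)|=0$. Moreover $s_0A$ is birational, and $A$ has no higher cohomology on semilocal schemes [CHK].

(b) The spectrum $f_1A$ is built from $s_1A$, $s_2A$ and $f_3A$. Apply $f_j$ to the Postnikov tower of $s_jA$. The resulting tower converges by (I), and its layers are motives by (III). Now apply (III) and (IV) modulo $n$.

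(c) The sheaf $A$ is $s$-generated if and only if $\pi_0f_sA\to A$ is onto. So (I) gives the first claim. By (a), all field-valued sections of $A_{-j}$ are then $R$-trivial for $j<s$. This property passes to Weil restrictions. Conversely it implies $s$-generation: the last nonzero contraction of a quotient would be birational, and would have no $R$-trivial elements except $0$.

For the last claim, (III) reduces us to the divisibility of $\pi_0(\Gm^{\wedge s}\wedge\Sigma^\infty_{\P^1}Y_+)(k)$, for $Y$ smooth. Using a normal crossings compactification, we may replace $Y_+$ by $\Sigma^{-j}\mathrm{Th}(V)$, with $V$ a bundle of rank $j$ on a smooth projective variety $Z$ of dimension $d$. By duality the group is then $H^d(Z,K^{MW}_{d+j+s})$, twisted by a line bundle. This is a quotient of a sum of groups $K^{MW}_{j+s}(L)$ with $L/k$ finite. Since $j+s>\cd L$, these are divisible by the Milnor and Bloch--Kato conjectures. \hfill$\square$

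\section{Residues for sheaves of groups}

Let $\Gamma$ be an invariant group and $D\subset S$ a smooth divisor with equation $\pi$ in a smooth scheme. By homotopy purity, torsors on $S$ trivialized off $D$ are classified by $\Gamma_{-1}(D)$. So $\gamma\in\Gamma(S-D)$ has a residue $\partial\gamma\in\Gamma_{-1}(D)$, compatible with transversal pull-back. We have $\partial\gamma=\partial\gamma'$ if and only if $\gamma^{-1}\gamma'\in\Gamma(S)$, and $\partial(a(\pi))=a|_D$ for $a\in\Gamma_{-1}(S)$.

For $U=\A^1_F-Z$ with $1\in U$, let $\Gamma^U(S)$ be the group of sections over $U\times S$ which are trivial at $1$. This is an invariant group over $F$, being $\pi_1$ of a motivic space. Residues give an isomorphism of pointed sheaves of \emph{sets}
$$\Gamma^U\cong\prod_{x\in Z}\Res_{F(x)/F}\,\Gamma_{-1}.\leqno(2.0.1)$$
If all points of $Z$ are rational, we can remove the poles of $\delta\in\Gamma^U(F)$ one at a time, and obtain
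$$\delta=\prod_{z\in Z}a_z(u_z),\qquad u_z=\frac{t-z}{1-z},\quad a_z\in\Gamma_{-1}(F).\leqno(2.0.2)$$

\begin{lem}
Let $O=\kappa\{\pi\}$ be a trait. Every $\gamma\in\Gamma(K)$ equals $c(\pi)$ for some $c\in\Gamma(\Gm\times O)$, and the reduction $\psi(\gamma)=\bar c\in\Gamma(\Gm\times\kappa)$ depends only on $\gamma$. Thus $\psi$ is a homomorphism. We have $\partial\gamma=\bar c\cdot\bar c(1)^{-1}$, so $\gamma\in\Gamma(O)$ if and only if $\psi(\gamma)$ is constant.
\end{lem}

\pf The existence of $c$ and the formula follow from the properties of $\partial$. Suppose $c(\pi)=1$, so that $\bar c$ is constant. On $S=\Spec O[v,w]/(vw-\pi)$ the section $c(v)$ has trivial residue along $v=0$, so it extends to $S$. It is constant on the closed fibre, which consists of two affine lines meeting in a point. Its value is $\bar c(1)$ at $(v,w)=(1,0)$ and $1$ at $(0,1)$. Hence $\bar c=1$. \hfill$\square$

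\begin{lem}
(a) Let $O=\kappa\{x_1,\dots,x_m,t\}$ and $V=\Spec\kappa\{x_1,\dots,x_m\}$. Let $Z\subset\Spec O$ be a hypersurface not containing the $t$-axis. Then $Z$ is closed in $\A^1_V$ and finite over $V$, and every $\gamma\in\Gamma(\Spec O-Z)$ is a product $\delta\gamma_0$, with $\gamma_0\in\Gamma(O)$, $\delta\in\Gamma(\A^1_V-Z)$ and $\delta(1)=1$.
\item (b) Every $\Gamma$-torsor on a connected essentially smooth semilocal scheme is trivial.
\end{lem}

\pf (a) By Weierstrass preparation, $Z$ is as stated and $\Spec O$ is a pro-Nisnevich neighbourhood of $Z$ in $\A^1_V$. So $\gamma$ defines a torsor on $\A^1_V$, and this torsor is trivial.

(b) The torsor is trivial off some divisor $Z$. By Gabber's presentation lemma [CHK] it comes from a torsor on $\A^1_V$, with $V$ semilocal, which is trivial off $Z$, and $Z$ is finite over $V$. As $\A^1_V-Z$ has a section over $V$, that torsor is trivial. \hfill$\square$

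\medskip
A linear change of coordinates makes (a) applicable to any hypersurface. For the next lemma compare [CH].

\begin{lem}
For a normal subsheaf $N\subset\Gamma$ with quotient $Q$ the following are equivalent.
\item (a) $N$ is an invariant group.
\item (b) A section of $\Gamma$ lies in $N$ as soon as it does so generically, and $Q(\A^1_F)=Q(F)$ for all fields $F$.
\item In this case $Q$ is an invariant group, and we call $N$ closed.
\end{lem}

\pf Assume (a). The first part of (b) follows from Lemma 2.1, and the second from the triviality of $N$-torsors on $\A^1_F$. Assume (b). Sections of $Q$ are determined generically, so $Q$ is $\A^1$-invariant. An $N$-torsor on $\A^1_O$ becomes trivial over $\Gamma$. It therefore comes from $Q(\A^1_O)=Q(O)$, and is trivial. This gives (a).

Next, a generic section of $Q$ on $\Spec O$ which is regular in codimension one is regular. Indeed, lift it to $\gamma=\delta\gamma_0$ as in 2.2 (a). The class of $\delta$ is regular on the generic fibre of $\A^1_V\to V$, so it is trivial.

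It remains to trivialize a $Q$-torsor $P$ on $\A^1_O$. If $O$ is a field, $P$ is given by finitely many local gluing data, which lift to $\Gamma$. So $P$ is trivial.

Let $O$ be a trait and choose a section $\sigma$ of $P$ over $\A^1_K$. Let $O'$ be the henselization at a closed point of the closed fibre. A section of $P$ over $O'$ has the form $\sigma q$ with $q\in Q(O'[1/\pi])$. Every $N$-torsor on $O'[1/\pi]$ comes from $\A^1_K$, because closed points of the former scheme have the same henselizations as their images in the latter. Hence $q$ lifts to some $\gamma\in\Gamma(O'[1/\pi])$. By Lemma 2.1 the residue $\partial\gamma$ is independent of the choices modulo $N_{-1}$. We get a section of $\Gamma_{-1}/N_{-1}$ over $\A^1_\kappa$, which is represented by a constant $a\in\Gamma_{-1}(\kappa)$. Then $\sigma\cdot a(\pi)$ extends in codimension one, hence everywhere.

For general $O$, trivialize $P$ along $t=0$. The unique section over the generic fibre with this value at $0$ extends in codimension one by the case of a trait, hence everywhere. \hfill$\square$

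\medskip
By (b), intersections and filtered unions of closed subgroups are closed. Let $\Gamma^{(s)}$ be the smallest closed subgroup containing the values of all sections of $\Gamma_{-s}$. Then $(\Gamma/\Gamma^{(s)})_{-s}=1$, and $\Gamma$ is $s$-generated if and only if $\Gamma=\Gamma^{(s)}$.

\begin{lem}
Let $M$ be an $\A^1$-invariant sheaf of groups whose restrictions to dense open subsets are injective, with $M_{-s}=1$. Let $\varphi:\Gamma\times P\to M$ be a morphism of sheaves of sets. Then $\varphi(g,p)=\varphi(1,p)$ for all sections $g$ of $\Gamma^{(s)}$.
\end{lem}

\pf Let $N$ consist of the sections $g$ with $\varphi(xgy,p)=\varphi(xy,p)$ for all $x,y,p$, after every base change. It is a normal subsheaf. It satisfies 2.3 (b) by the first two hypotheses on $M$, applied over the product with the scheme on which $x,y,p$ are defined. For $a\in\Gamma_{-s}$, the map $u\mapsto\varphi(xa(u)y,p)\varphi(xy,p)^{-1}$ is a section of $M_{-s}$. So $N\supset\Gamma^{(s)}$. \hfill$\square$

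\medskip
This has three consequences. First, $s$-generation is preserved by extending $k$ to a field $F$: use the sheaves $S\mapsto M(S_F)$. Second, if $N$ is closed in $\Gamma$, then $N^{(s)}$ is normal in $\Gamma$; in particular $\Gamma^{(s)}$ is $s$-generated. Third, the proof shows that the centralizer of a normal subsheaf is closed.

We write $[\Gamma,\Lambda]$ for the smallest closed subgroup containing the commutators.

\begin{lem}
If $\Gamma$ is $1$-generated and $\Lambda\subset\Gamma$ is closed and $s$-generated, $s\ge0$, then $[\Gamma,\Lambda]$ is $(s+1)$-generated.
\end{lem}

\pf Divide by $[\Gamma,\Lambda]^{(s+1)}$. Then the values of $\Gamma_{-1}$ commute with those of $\Lambda_{-s}$. As centralizers are closed, they commute with $\Lambda$, and then $\Gamma$ commutes with $\Lambda$. \hfill$\square$

\section{Local nilpotence}

The free invariant group on $\Gm\wedge\Gm$ is $K_2^{MW}$ [Mo1, Chapter 7]. Hence, if $a\in\Gamma_{-m}(F)$ and all variables but two are fixed, $a(\dots,u,\dots,v,\dots)$ depends only on $[u][v]\in K_2^{MW}(F)$. We have $[u][u]=[u][-1]$, and $[-1][-1]=0$ since $-1$ is a square. Therefore
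$$a(u_1,\dots,u_m)=1\quad\mbox{if three of the $u_i$ are equal.}\leqno(3.0.1)$$

\begin{lem}
The sheaf $\Gamma^U$ is nilpotent. In particular $\Gamma_{-1}$ is nilpotent.
\end{lem}

\pf Let $Z=\A^1_F-U$ have $d$ geometric points, $e$ of which are not rational, and put $l=2d+1$. Let $m\ge(e+1)l$, and let $f\in\Gamma(U^m)$ be trivial whenever a coordinate is $1$. We claim that $f(\tau,\dots,\tau)=1$ for all $\tau\in U(F)$. The lemma follows by taking iterated commutators for $f$ and the generic point for $\tau$.

We use induction on $e$, for all $F$ and $\Gamma$. Put $f'=f(t_1,\dots,t_l,\tau,\dots,\tau)$, and let $x\in Z$ be non-rational. The residue of $f'$ along $t_i=x$ is the value at $(\tau,\dots,\tau)$ of a section of $\Gamma_{-1}$ of the same kind, in $m-l$ variables, over a field containing $F(x)$. It is trivial by induction. So $f'$ has poles only at rational points of $Z$. Applying (2.0.2) in each variable, we write $f'$ as a product of sections $a(u_{z_1}(t_1),\dots,u_{z_l}(t_l))$ with $a\in\Gamma_{-l}(F)$. Three of the $z_i$ coincide, so (3.0.1) proves the claim. \hfill$\square$

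\begin{theo}
Let $G$ be $1$-generated. Then $G(F)$ is locally nilpotent for every field $F$. If $F$ is algebraically closed, $G(F)$ is generated by the elements $a(u)$ with $a\in G_{-1}(F)$ and $u\in F^\times$; in particular all its elements are $R$-trivial.
\end{theo}

\pf Suppose we have normal subgroups $H(F)\subset G(F)$ which contain the $R$-trivial elements, are stable under field extension, and are stable under reduction $G(O)\to G(\kappa)$ for traits. Then $S\mapsto G(S)\cap H(k(S))$ is a subsheaf. If $\gamma\in G(F(t))$ is regular at $\tau\in F$, then $\gamma(t)\gamma(\tau)^{-1}$ is $R$-trivial over $F(t)$. So this subsheaf is closed. It contains the values of $G_{-1}$, so $H=G$.

For the first claim, let $H(F)$ consist of the elements whose normal closure in $G(F')$ is nilpotent of bounded class, for all extensions $F'/F$. It is a subgroup by Fitting's theorem. It contains the $R$-trivial elements by Lemma 3.1, since evaluation maps $G^U(F')$ onto a normal subgroup of $G(F')$. It is stable under reduction, since $G(\kappa'\{\pi\})\to G(\kappa')$ is onto for every $\kappa'\supset\kappa$. By Fitting's theorem again, $H(F)$ is locally nilpotent.

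For the second claim, let $H(F)$ consist of the elements which become products of elements $a(u)^{\pm1}$ over $\overline F$. It contains the $R$-trivial elements by (2.0.2). To check stability under reduction, pass to a finite extension of the trait and apply the homomorphism $\gamma\mapsto\psi(\gamma)(1)$. Write $u=\pi^mw$ with $w$ a unit, and $a=b(\pi)a_0$ with $b\in G_{-2}(O)$ and $a_0\in G_{-1}(O)$. Then $a(u)=c(\pi)$ for $c(v)=b(v)(v^mw)\,a_0(v^mw)$. So the image of $a(u)$ is $\bar c(1)=\bar a_0(\bar w)$. \hfill$\square$

\begin{coro}
The torsion elements of a $1$-generated group $G$ form a closed subgroup $T$.
\end{coro}

\pf We check 2.3 (b), whose first part is clear. Let $\gamma\in G(F(t))$ be regular modulo $T$ at every point of $\A^1_F$. If $\theta$ is a torsion element of a nilpotent group containing $g$, then $(\theta g)^m=g^m$ for some $m\ge1$. So a power $\gamma^m$ is regular, hence constant. Roots are unique in a torsion-free locally nilpotent group, so $\gamma$ is constant modulo $T$. \hfill$\square$

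\section{The treatment of contractions}

\begin{lem}
Proposition 1.2 (c) holds for nilpotent $s$-generated groups $\Lambda$. If moreover $\Lambda$ is a torsion sheaf, $s\geq3$ and $s>\cd k$, then $\Lambda(k)=1$.
\end{lem}

\pf The terms of the upper central series are closed, so the series $\Lambda$, $[\Lambda,\Lambda]$, $[\Lambda,[\Lambda,\Lambda]],\dots$ terminates. Its layers are abelian, and $s$-generated by Lemma 2.5. Contraction and Weil restriction are exact, and a central extension of divisible groups is divisible. Finally, an abelian $s$-generated torsion sheaf $A$ is the union of the $A[n]^{(s)}$. The sections of these over $k$ are divisible and killed by $n$. \hfill$\square$

\medskip
For abelian sheaves the next theorem is Levine's result (I). Step 2 of the proof adapts the projection argument of [Le3] and [Ba, \S3].

\begin{theo}
If $\Gamma$ is any $(s+1)$-generated group, then $\Gamma_{-1}$ is $s$-generated.
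\end{theo}

\pf We may assume $s\ge1$. Put $N=(\Gamma_{-1})^{(s)}$ and $M=\Gamma_{-1}/N$. The group $N$ is nilpotent and $s$-generated, and $M_{-s}=1$. We must show $M=1$.

By Lemma 2.4, $\Gamma$ acts trivially on $M$ by conjugation. So for a trait, Lemma 2.1 shows that
$$\rho:\Gamma(K)\to M(\kappa),\qquad\rho(\gamma)=\partial\gamma\bmod N,$$
is a homomorphism. Changing $\pi$ changes $\partial$ by a pointed automorphism of $\Gamma_{-1}$ over $\kappa$, which preserves $N$ by Lemma 2.4. So the condition $\rho=1$ does not depend on $\pi$.

\item\emph{Step 1. If $\delta\in\Gamma(F(t))$ has $\rho=1$ at all closed points of $\A^1_F$, then $\rho=1$ at $\infty$.}

Under (2.0.1), the residue at $\infty$ gives a morphism of pointed sheaves $\prod\Res_{F(x)/F}N\to M$. The source is $s$-generated by Lemma 4.1, so the morphism is trivial by Lemma 2.4.

\item\emph{Step 2. Let $S$ be essentially smooth, and let $\gamma\in\Gamma(k(S))$ have $\rho=1$ along all prime divisors. Let $f:\Spec O\to S$ be a trait whose generic point lands where $\gamma$ is defined. Then $\rho(f^*\gamma)=1$.}

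Replace $f$ by its graph and henselize. Then $S=\Spec\kappa\{x_1,\dots,x_m,t\}$ and $f$ is the $t$-axis. Write $\gamma=\delta\gamma_0$ as in 2.2 (a), and let $b\in\Gamma_{-1}(V)$ be the residue of $\delta$ along $t=\infty$. By Step 1, $b$ lies in $N$ generically, hence over $V$. On the closed fibre, $\delta$ is an element $a\in\Gamma_{-1}(\kappa)$, and $a(u)=\bar b(u^{-1})$. So $a\in N(\kappa)$ by Lemma 2.4, and $a=\partial(f^*\gamma)$.

\item\emph{Step 3. Let $O$ be a trait, and let $\gamma\in\Gamma(K(t))$ have $\rho=1$ at all closed points of $\A^1_K$. Then $\rho(\gamma(e))$ is the same for all $e\in K$ at which $\gamma$ is defined.}

Let $\rho_v(\gamma)\in M(\kappa(t))$ be the value of $\rho$ along the closed fibre of $\A^1_O$. We show that it is regular at each closed point $y$. After an unramified extension of $O$ and a translation, $y$ is the origin. By (2.0.1), choose $\delta\in\Gamma(K(t))$ with the same residues as $\gamma$ at the points specializing to $y$, and with no other poles in $\A^1_K$. Then $\rho_v(\delta^{-1}\gamma)$ is regular at $y$.

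By Step 1 the residue $\nu$ of $\delta$ at $\infty$ lies in $N(K)$. Write $\delta=\nu(1/t)\,\delta'$. All poles of $\delta'$ in $\P^1_K$ specialize to $y$. So $\rho_v(\delta')$ is regular on $\P^1_\kappa-\{y\}$, hence constant. Now write $\nu=b(\pi)\nu_0$ with $b\in N_{-1}(O)$ and $\nu_0\in N(O)$. The residue of $\nu(1/t)$ along the closed fibre is $v\mapsto\bar b(v)(1/t)$. Exchanging the two variables defines a morphism of pointed sheaves $N_{-1}\to M_{-1}$. It is trivial by Lemma 2.4, because $N_{-1}$ is $(s-1)$-generated by Lemma 4.1. So $\rho_v(\nu(1/t))=1$, and $\rho_v(\gamma)$ is regular at $y$.

Thus $\rho_v(\gamma)\in M(\kappa)$. Choose $g\in\Gamma(K)$ with $\rho(g)=\rho_v(\gamma)$. Step 2, applied to $g^{-1}\gamma$ on $\A^1_O$, gives $\rho(\gamma(e))=\rho(g)$ for $e\in O$. Any two points become integral after rescaling $t$, which finishes Step 3.

\item\emph{Step 4.} Let $H(S)$ consist of the $\gamma\in\Gamma(S)$ with $\rho(f^*\gamma)=1$ for all traits and all morphisms $f:\Spec K\to S$. This is a normal subsheaf. By Step 2, applied to a smooth compactification of $S$, membership in $H$ can be tested generically.

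Let $\gamma\in\Gamma(F(t))$ be regular modulo $H$ at all points of $\A^1_F$. Then $\rho=1$ at these points. Spread $\gamma$ out over a model of $F$, with \'etale polar divisor, and apply Step 3 to its pull-backs. We find $\gamma(t)\gamma(\tau)^{-1}\in H$ for general $\tau\in F$. So $H$ is closed.

Let $O$ be a trait and $a\in\Gamma_{-s-1}(K)$. View $a$ as a rational section on $(\P^1_O)^{s+1}$. Its residues along the closed fibre and the divisors $u_i=0,\infty$ are values of sections of $(\Gamma_{-1})_{-s}$, so they lie in $N$. By Step 2, $\rho(a(u))=1$ for all $u\in(K^\times)^{s+1}$. Hence $H\supset\Gamma^{(s+1)}=\Gamma$. Finally, each $a\in\Gamma_{-1}(F)$ is the residue at $t=0$ of $a(t)\in H(F(t))$. So $a\in N(F)$. \hfill$\square$

\begin{coro}
Let $\Gamma$ be $r$-generated with $r\ge4$, and let $\cd F<r-1$. Then the $R$-trivial elements of $\Gamma(F)$ form a divisible group. If $\Gamma$ is a torsion sheaf, then $\Gamma_{-1}(F)=1$.
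\end{coro}

\pf The group $\Gamma_{-1}$ is nilpotent and $(r-1)$-generated, so Lemma 4.1 over $F$ gives the second claim. It also shows that the right side of (2.0.1) is $(r-1)$-generated. By Lemma 2.4, so is $\Gamma^U$. Hence $\Gamma^U(F)$ is divisible, by Lemmas 3.1 and 4.1. \hfill$\square$

\section{Birational localization}

From now on $k$ is algebraically closed, and presheaves are defined on connected smooth varieties. Birational presheaves are Nisnevich sheaves, and they are $\A^1$-invariant [KS, 1.7.2]. They are stable under sectionwise colimits and under internal Hom from a variety. Hence $L_b$ commutes with sectionwise colimits and with finite products.

If $\Y\to\X\to\mathcal B$ is a fibre sequence of sheaves with $\mathcal B$ connected, then $\X$ is the Borel construction of $\Omega\mathcal B$ acting on $\Y$. So $L_b$ \emph{preserves fibre sequences with connected base}. It also preserves connectivity, by induction on $L_b\mathcal B=B(L_b\Omega\mathcal B)$.

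For a presheaf $P$, let $P^j(S)$ be the colimit of the $P(W)$, where $W$ runs through the open subsets of $\Delta^j\times S$ containing the vertex sections. Put $\cS P=|P^\bullet|$, so that $\cS P(O)=|P(\hD^\bullet_O)|$.

\begin{lem}
The map $P\to\cS P$ is an $L_b$-equivalence. Suppose that $\cS P(O)\to\cS P(F)$ is an equivalence for every $O$ with fraction field $F$. Then $\cS P(O)\simeq L_bP(O)$ for every $O$. The same implication holds with ``equivalence'' replaced by ``isomorphism on homology with coefficients $\Z/n$''.
\end{lem}

\pf It suffices to treat $P\to P^j$ for a representable $P=Y$. Take a vertex of $\Delta^j$ as origin. Then $Y$ is the image of the idempotent $\epsilon:f\mapsto f(0)$ of $Y^j$, and we must show $L_b\epsilon\simeq\mathrm{id}$.

The presheaf $Y^j$ is the realization of the simplicial presheaf $\mathcal N$ whose $m$-simplices are the data $(W_0\supset\dots\supset W_m,\ f:W_0\to Y)$. Define $\mathcal N'\subset\mathcal N\times\A^1$ by requiring that $\lambda v\in W_m$ for all vertices $v$. Over each $S$-point of $\mathcal N_m$ this is an open subset of $\A^1_S$ containing $\lambda=0,1$. So $\mathcal N'\to\mathcal N$ is an $L_b$-equivalence, and these two sections become homotopic. Their composites with the map $\mathcal N'\to Y^j$, $(f,\lambda)\mapsto f(\lambda\,\cdot)$, are $\epsilon$ and the identity.

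The hypothesis says that, on the small site of any $S$, the sheafification of $\cS P$ is the direct image of its restriction to the generic point. So it is birational, and equals $L_bP$. For the last claim apply the same argument to chains, noting that the chains on a birational presheaf are birational. \hfill$\square$

\medskip
We call a space \emph{acyclic}, or a map a \emph{homology equivalence}, if it is so with all finite constant coefficients. Uniquely divisible locally nilpotent groups have acyclic classifying spaces, being unions of iterated central extensions of $\Q$-vector spaces.

If $O$ has residue field $k$, write $\X(O|k)$ for the fibre of the retraction $\X(O)\to\X(k)$, and put
$$\Phi(\X)=\mathrm{fibre}\bigl(\X(O|k)\to(L_b\X)(O|k)\bigr).$$

\begin{defi}
A pointed connected motivic space $\X$ is relatively rigid if $\Phi(\X)$ is acyclic for all such $O$.
\end{defi}

\begin{prop}
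(a) Let $\Y\to\X\to\mathcal B$ be a fibre sequence of connected motivic spaces. If $\Y$ and $\mathcal B$ are relatively rigid, so is $\X$.
\item (b) If $\Lambda$ is a nilpotent invariant group, then $B\Lambda$ is relatively rigid, and $\cS B\Lambda(O)\simeq L_bB\Lambda(O)$ for all $O$.
\item (c) Simply connected motivic spaces are relatively rigid.
\end{prop}

\pf The functor $\Phi$ preserves such fibre sequences, which gives (a). For abelian $A$ and $i\ge1$, Proposition 1.2 (a) and Lemma 5.1 identify $L_bK(A,i)$ with $\Omega^\infty\Sigma^is_0A$, and with $\cS K(A,i)$ on stalks. So $\Phi(K(A,i))=\Omega^\infty\Sigma^if_1A(O|k)$. This is connected by (I), and acyclic by 1.2 (b).

For (b) use the upper central series. By 2.2 (b), a short exact sequence of invariant groups stays exact on $\hD^j_O$, so $\cS B(-)(O)$ turns it into a fibre sequence. For (c) use the Postnikov tower and the fact that $L_b$ preserves connectivity. \hfill$\square$

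\section{The rigidity theorem}

\begin{theo}
Every pointed connected motivic space is relatively rigid.
\end{theo}

\pf By 5.3 (a) and (c) it suffices to treat $BG$ for an invariant group $G$. The group $G/G^{(1)}$ is birational, and so is its classifying space. So we may assume that $G$ is $1$-generated. By Corollary 3.3 it remains to treat $T$ and $\overline G=G/T$.

Let $O$ be the henselization of a $d$-dimensional variety at any point, with fraction field $F$. Fix $m$, and choose $r\ge d+m+4$. We work in simplicial degrees $j\le m$. This determines realizations in a range that tends to infinity with $m$, and we omit this qualification below.

\item\emph{The torsion part.} Put $T_0=T$ and $T_{i+1}=[G,T_i]$. Then $T/T_r$ is nilpotent, and $T_r$ is $r$-generated by Lemma 2.5. By Corollary 4.3, all residues of sections of $T_r$ on $\Delta^j_O$ vanish. Hence
$$T_r(\hD^j_O)=T_r(\hD^j_F)=T_r(O).$$
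So $\cS BT(O)\to\cS B(T/T_r)(O)$ has fibre $BT_r(O)$, and the same holds over $F$ and over $k$. By 5.3 (b) and Lemma 5.1 we get $\cS BT(O)\simeq L_bBT(O)$. When $O$ has residue field $k$, we also get $\Phi(BT)\simeq\Phi(B(T/T_r))$. Thus $BT$ is relatively rigid.

\item\emph{The torsion-free part.} Let $\Gamma$ be the $r$-th term of the closed lower central series of $\overline G$. It is $r$-generated, and $\Lambda=\overline G/\Gamma$ is nilpotent. Let $D_j(O)\subset\Gamma(\hD^j_O)$ consist of the sections which are $R$-trivial over the function field. It is normal in $\overline G(\hD^j_O)$.

\item\textbf{Claim 1:} $D_j(O)$ is uniquely divisible.

By Corollary 4.3, each of its elements has an $R$-trivial $n$-th root $h$ over the function field. At a prime divisor, $\psi(h)^n$ is constant. The sections of $\Gamma$ are torsion-free and locally nilpotent, so roots are unique, and $\psi(h)$ is constant. By Lemma 2.1, $h$ is regular.

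\item\textbf{Claim 2:} $\Gamma(\hD^\bullet_O)/D_\bullet(O)$ is the constant simplicial group $\Gamma(F)/D_0(F)$.

The line from the generic point of $\Delta^j_F$ to a vertex shows that a section differs from its value at that vertex by an $R$-trivial element. An element of $\Gamma(F)$ which is $R$-trivial over $F(t_1,\dots,t_j)$ is $R$-trivial over $F$, by specialization. Finally $\Gamma(O)\to\Gamma(F)/D_0(F)$ is onto by 2.2 (a), since $\delta$ is $R$-trivial over $F$. This proves Claim 2.

\medskip
By Claim 1, dividing $\overline G(\hD^\bullet_O)$ by $D_\bullet(O)$ does not change the homology of its classifying space. By Claim 2, the quotient is an extension of $\Lambda(\hD^\bullet_O)$ by $\Gamma(F)/D_0(F)$. The same holds with $F$ in place of $O$. So 5.3 (b) shows that $\cS B\overline G(O)\to\cS B\overline G(F)$ is a homology equivalence. Put $W=L_bB\overline G$. By Lemma 5.1,
$$\cS B\overline G(O)\to W(O)\quad\mbox{is a homology equivalence for every $O$.}\leqno(6.1.1)$$

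Now let $O$ have residue field $k$. Let $E_j$ be the kernel of the split surjection $\overline G(\hD^j_O)\to\overline G(\hD^j_k)$, and define $E^\Lambda_j$ in the same way for $\Lambda$. By Theorem 3.2 and Claim 2, $D_j(k)=\Gamma(\hD^j_k)$. So $E_j\cap D_j(O)$ is uniquely divisible. The quotient of $E_\bullet$ by this subgroup is an extension of $E^\Lambda_\bullet$ by the constant group $\Gamma(F)/D_0(F)$. The map $BE^\Lambda_0\to B|E^\Lambda_\bullet|$ has acyclic fibre by 5.3 (b). Hence $BE_0\to B|E_\bullet|$ is a homology equivalence. In other words,
$$B\overline G(O|k)\to\cS B\overline G(O|k)\quad\mbox{is a homology equivalence.}\leqno(6.1.2)$$

The sheaf $\pi_1W$ is the universal birational sheaf of groups under $\overline G$, so it is trivial. The space $\cS B\overline G(k)$ is simply connected by Theorem 3.2. We may therefore apply the comparison theorem for Serre spectral sequences to (6.1.1) for $O$ and $k$. It shows that $\cS B\overline G(O|k)\to W(O|k)$ is a homology equivalence. By (6.1.2), so is $B\overline G(O|k)\to W(O|k)$. The target is simply connected, because $W(O)\to W(k)$ has a section. So the fibre $\Phi(B\overline G)$ is acyclic. \hfill$\square$

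\bigskip\noindent\textbf{Proof of Theorem 0.4} Put $G=\pi_1\X$. If $Q$ is an invariant quotient of $G$ with $Q_{-1}=1$, then $BQ$ is birational, so $\X\to BQ$ is null and $Q=1$. Thus $G$ is $1$-generated, and Theorem 3.2 gives the first claim.

Let $F$ be algebraically closed. For $u\in F^\times$, let $\langle u\rangle$ be the divisible group of those $v$ having a positive power in $u^\Z$. The group $K_2^{MW}(F)=K_2(F)$ is torsion-free, so $[v][w]=0$ for $v,w\in\langle u\rangle$. Hence each $a\in G_{-1}(F)$ restricts to a homomorphism on $\langle u\rangle$.

For a finite set $I\subset F^\times$, let $G_I$ be generated by all $a(\langle u\rangle)$ with $u\in I$. A commutator of more than $|I|$ generators involves two arguments from the same $\langle u\rangle$, so it is trivial. Thus $G_I$ is nilpotent and generated by divisible subgroups. Such a group is divisible, and its torsion subgroup $T_I$ is central and divisible. By Theorem 3.2, $G(F)$ is the union of the $G_I$. \hfill$\square$

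\bigskip\noindent\textbf{Proof of Theorem 0.3} (b) By Theorem 6.1, $\X(O|k)$ is acyclic whenever $O$ has residue field $k$. So the map from the constant presheaf $C_*(\X(k),\Z/n)$ to $C_*(\X(-),\Z/n)$ is a quasi-isomorphism on \'etale stalks at closed points. It is therefore an \'etale local quasi-isomorphism. Taking derived homomorphisms into $\Z/n$ gives (b).

(a) The base change of $\X$ to $K$ is birationally trivial, with $\X(K)$ as its space of global sections. \'Etale cohomology is invariant under this base change, so by (b) the map $\X(k)\to\X(K)$ is a homology equivalence. Also $V(k)\to V(K)$ is injective, since $K$ is a union of smooth $k$-algebras, each with a $k$-point. This settles (3).

For (1) and (2), let $F$ be $k$ or $K$, and keep the notation of the previous proof. The expression $(a_1(v_1)-1)\cdots(a_m(v_m)-1)\xi$, for $\xi\in\pi_i(\X(F))$, is the value of a section of $(\pi_i\X)_{-m}$. So $G_I$ acts nilpotently on the higher homotopy groups, and the covering $X_I$ of $\X(F)$ with fundamental group $G_I$ is a nilpotent space.

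Let $X_I'$ be its covering with fundamental group $T_I$. The uniquely divisible group $G_I/T_I$ acts nilpotently on $H_*(X_I',\Z/n)$, hence trivially. So $X_I'\to X_I$ is a homology equivalence. Passing to the limit, we find that the covering $X'(F)\to\X(F)$ with fundamental group $G(F)_{tors}$ is a homology equivalence. Since $T_I\otimes T_I=0$, the square of the augmentation ideal of $T_I$ kills the higher homotopy groups. Hence $X'(F)$ is nilpotent.

Thus $X'(k)\to X'(K)$ is an equivalence after completion at any prime $\ell$. Consider the exact sequences [BK, VI.5.1]
$$0\to\mathrm{Ext}(\Z/\ell^\infty,\pi_i)\to\pi_i\bigl(X'(F)^\wedge_\ell\bigr)\to\mathrm{Hom}(\Z/\ell^\infty,\pi_{i-1})\to0 .$$
The map from the sequence for $k$ to that for $K$ is bijective in the middle and injective on the right, hence bijective everywhere. So the cokernels of the injections $\pi_iX'(k)\to\pi_iX'(K)$ are uniquely $\ell$-divisible. This proves (a).

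(c) The presheaf $S\mapsto\mathrm{Map}(S^{an},X^{an})$ is a motivic space, which gives the map $(L_{mot}X)(\C)\to X^{an}$. It is a homology equivalence by (b) and Artin's comparison theorem. For $U$ as in 0.2 (i), the map $\pi_1(U^{an})\to\pi_1(X^{an})$ is both onto and trivial, so $X^{an}$ is simply connected.

The fibre of $X'(\C)\to X^{an}$ is therefore nilpotent and acyclic, and its homotopy groups $V_i$ are uniquely divisible. The group $V_1$ is a central extension of a divisible abelian torsion group, so it is abelian. The homotopy sequence of this fibration is the sequence asserted in (c). \hfill$\square$

\section*{References}
\small

\item [AD] A. Ananyevskiy, A. Druzhinin, Rigidity for linear framed presheaves and generalized motivic cohomology theories, Adv. Math. 333 (2018).
\item [ABH] A. Asok, T. Bachmann, M. J. Hopkins, On $\P^1$-stabilization in unstable motivic homotopy theory, arXiv:2306.04631.
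\item [AM] A. Asok, F. Morel, Smooth varieties up to $\A^1$-homotopy and algebraic $h$-cobordisms, Adv. Math. 227 (2011).
\item [Ba] T. Bachmann, The zeroth $\P^1$-stable homotopy sheaf of a motivic space, arXiv:2003.12021.
\item [BY] T. Bachmann, M. Yakerson, Towards conservativity of $\Gm$-stabilization, Geom. Topol. 24 (2020).
\item [BK] A. K. Bousfield, D. M. Kan, Homotopy limits, completions and localizations, Lecture Notes in Math. 304.
\item [CH] U. Choudhury, A. Hogadi, The Hurewicz map in motivic homotopy theory, Ann. K-Theory 7 (2022).
\item [CHK] J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, The Bloch--Ogus--Gabber theorem, Fields Inst. Commun. 16 (1997).
\item [Ja] U. Jannsen, Rigidity theorems for $\mathcal K$- and $\mathcal H$-cohomology and other functors, arXiv preprint (2015).
\item [KS] B. Kahn, R. Sujatha, Birational geometry and localisation of categories, Doc. Math., Extra Volume Merkurjev (2015).
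\item [Le1] M. Levine, Chow's moving lemma and $\A^1$-homotopy theory, $K$-Theory 37 (2006).
\item [Le2] M. Levine, The homotopy coniveau tower, J. Topol. 1 (2008).
\item [Le3] M. Levine, Slices and transfers, Doc. Math., Extra Volume Suslin (2010).
\item [Le4] M. Levine, Convergence of Voevodsky's slice tower, Doc. Math. 18 (2013).
\item [Le5] M. Levine, A comparison of motivic and classical stable homotopy theories, J. Topol. 7 (2014).
\item [Ma] K. Mattis, Unstable \'etale motives, arXiv:2507.20320.
\item [Mo1] F. Morel, $\A^1$-algebraic topology over a field, Lecture Notes in Math. 2052.
\item [Mo2] F. Morel, On the Friedlander--Milnor conjecture for groups of small rank, Current Developments in Mathematics 2010.
\item [Su] A. Suslin, On the $K$-theory of algebraically closed fields, Invent. Math. 73 (1983).
\item [SV] A. Suslin, V. Voevodsky, Singular homology of abstract algebraic varieties, Invent. Math. 123 (1996).

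\end{document}
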